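\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
 \newtheorem{thm}{Theorem}[section]
 \newtheorem{lem}[thm]{Lemma}
 \newtheorem{cor}[thm]{Corollary}
 \newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
 \newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
 \newtheorem{rem}[thm]{Remark}

\newcommand{\Mod}{{\rm Mod}}
\newcommand{\PMod}{{\rm PMod}}
\newcommand{\Br}{{\rm Br}}
\newcommand{\Tor}{{\rm Tor}}
\newcommand{\cali}{\mathcal{I}}
\newcommand{\calk}{\mathcal{K}}
\newcommand{\cald}{\mathcal{D}}
\newcommand{\calu}{\mathcal{U}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\calb}{\mathcal{B}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bt}{b^{(2)}}

\begin{document}

\title[$\ell^2$-Betti numbers of the Torelli group]{$\ell^2$-Betti numbers of the Torelli group and the Johnson kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

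\begin{abstract}
We compute all $\ell^2$-Betti numbers of the Torelli group, the Johnson kernel and every term of the Johnson filtration for a closed surface of genus $g\geq 3$.
They are infinite in degree $2g-3$ and zero in all other degrees.
The same holds for any subgroup of the Torelli group containing a term of its lower central series and, in degree $2g+p-3$, for surfaces with $p$ boundary components.
As an application, no group of type $FP_{2g+p-3}$ is measure equivalent to any of these groups.
\end{abstract}

\maketitle


\section{Introduction}

Let $S=S_{g,p}$ be the compact oriented surface of genus $g$ having $p$ boundary circles, and let $\bar S$ be the closed surface obtained by capping them with disks.
We write $\Mod^*(S)$ for the extended mapping class group and $\PMod(S)$ for the pure mapping class group, isotopies being free on the boundary.
The {\it Torelli group} $\cali(S)$ is the kernel of the action of $\PMod(S)$ on $H_1(\bar S;\Z)$.
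The {\it Johnson kernel} $\calk(S)$ is its subgroup generated by twists about separating curves.
The lower central series of a group $G$ is denoted by $G=\gamma_1G\geq \gamma_2G\geq \cdots$.
For closed $S$, the group $\calk(S)$ contains $\gamma_2\cali(S)$ \cite{johnson2}, and every term of the Johnson filtration contains some $\gamma_c\cali(S)$.

These groups share many rigidity properties with the mapping class group.
Their commensurators are described in \cite{bm}, \cite{bm-normal} and \cite{farb-ivanov}.
Kida \cite{kida-inj} describes the injections of $\calk(S)$ into $\cali(S)$ and the commensurators of all groups lying between the two.
Chifan and Kida \cite{ck} prove orbit equivalence superrigidity for actions of $\cali(S)$ and $\calk(S)$.

The basic numerical invariants in orbit equivalence theory are the $\ell^2$-Betti numbers $\bt_k$ (see \cite{cg} and \cite{gab}).
For $\PMod(S)$, they are non-zero exactly in degree $3g+p-3$.
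This follows from theorems of Gromov \cite{gromov} and McMullen \cite{mcmullen}, as explained in \cite{kida-mem}, and the argument needs moduli space to have finite volume.
For the closed surface of genus two, $\cali(S)$ is free of infinite rank \cite{mess}.
As far as we know, the $\ell^2$-Betti numbers of $\cali(S)$ and $\calk(S)$ have not been determined for any $g\geq 3$.
The closest result we are aware of is that of Gaboriau and No\^us \cite{gn}, who prove non-vanishing in the top degree for the Torelli groups of free groups.
We prove the following:

\begin{thm}\label{thm-closed}
Let $S$ be a closed surface of genus $g\geq 3$.
Let $\Gamma$ be the Torelli group, the Johnson kernel or any term of the Johnson filtration for $S$.
Then
\[\bt_k(\Gamma)=\begin{cases}\infty & \textrm{if } k=2g-3,\\ 0 & \textrm{if } k\neq 2g-3.\end{cases}\]
\end{thm}

This is a special case of the next theorem.

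\begin{thm}\label{thm-main}
Let $S=S_{g,p}$ with $g\geq 3$ and $p\geq 0$, and put $n=2g+p-3$.
Let $\Gamma$ be a subgroup of $\Mod^*(S)$.
\begin{enumerate}
\item[(i)] If $[\gamma_c\cali(S):\Gamma\cap \gamma_c\cali(S)]<\infty$ for some $c$, then $\bt_k(\Gamma)=0$ for all $k<n$.
\item[(ii)] If $[\Gamma:\Gamma\cap \cali(S)]<\infty$, then $\bt_k(\Gamma)=0$ for all $k>n$.
\item[(iii)] If both hypotheses hold, then $\bt_n(\Gamma)=\infty$.
\end{enumerate}
\end{thm}

Let us compare this with what is known about ordinary homology when $S$ is closed.
Bestvina, Bux and Margalit \cite{bbm} show that $\cali(S)$ and $\calk(S)$ have cohomological dimension $3g-5$ and $2g-3$, respectively.
The group $H_k(\cali(S);\Z)$ is infinitely generated for $2g-3\leq k\leq 3g-5$ by \cite{bbm} and \cite{gai-inf}.
Gaifullin has recently shown that it is finitely generated for $k\leq g-2$ \cite{gai-fg} and for $(g,k)=(3,2)$ \cite{gai-3}.
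According to Theorem \ref{thm-closed}, exactly one of the $g-1$ degrees in which infinite generation is known carries $\ell^2$-homology, and no lower degree does.
We do not decide whether ordinary homology is finitely generated in all degrees below $2g-3$.

Since the $\ell^2$-Betti numbers of measure equivalent groups are proportional, we obtain the following:

\begin{cor}\label{cor-me}
Let $S$, $n$ and $\Gamma$ be as in Theorem \ref{thm-main} (iii).
No group of type $FP_n$ over $\Q$ is measure equivalent to $\Gamma$.
In particular, $\Gamma$ is not of that type.
Moreover, $\chi(S)$ is determined by the measure equivalence class of $\Gamma$.
\end{cor}

There is also a consequence for ordinary homology.
For $\Gamma=\calk(S)$, it is a theorem of Gaifullin \cite{gai-top}.

\begin{cor}\label{cor-top}
Let $S$ be a closed surface of genus $g\geq 3$, and let $\Gamma$ be a subgroup of $\calk(S)$ containing some $\gamma_c\cali(S)$.
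Then $H_{2g-3}(\Gamma;\Q)$ is infinite dimensional.
\end{cor}

The main difficulty is assertion (i) of Theorem \ref{thm-main}.
If a normal subgroup of infinite index has vanishing $\ell^2$-Betti numbers below degree $k$ and a finite one in degree $k$, then those of the ambient group vanish up to degree $k$ (see \cite{gab}, \cite{luck} and \cite{st}).
The normal subgroups that arise in our situation, such as the commutator subgroup of a point-pushing group, violate this finiteness assumption.
We replace it with a comparison of growth rates.

\begin{thm}\label{thm-growth}
Let $E$ and $N$ be normal subgroups of a countable group $G$.
Suppose that
\begin{itemize}
\item $E$ is of type $FP_\infty$, and $N$ is locally indicable;
\item $E/(E\cap N)$ is virtually nilpotent; and
\item $N/(E\cap N)$ contains a non-abelian free group.
\end{itemize}
If $k\geq 0$ and $\bt_j(E\cap N)=0$ for all $j<k$, then $\bt_j(N)=0$ for all $j\leq k$.
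\end{thm}

Section \ref{sec-pre} collects the facts we need about surfaces and $\ell^2$-Betti numbers, and Section \ref{sec-str} outlines the proof.
Theorem \ref{thm-growth} is proved in Section \ref{sec-ext}.
In Section \ref{sec-tower} we define the subgroups of $\PMod(S)$ over which the induction runs.
Vanishing in low and in high degrees is shown in Sections \ref{sec-low} and \ref{sec-high}, respectively.
Theorem \ref{thm-main} and its corollaries are deduced in Section \ref{sec-proof}.


\section{Preliminaries}\label{sec-pre}

\subsection{Terminology}

All surfaces are compact and oriented.
For the standard facts in this subsection, we refer to Chapters 3 and 4 of \cite{fm}.
By a {\it surface group} we mean the fundamental group of a connected surface of negative Euler characteristic, with or without boundary.
Every non-trivial normal subgroup of a surface group contains a non-abelian free group.
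For $h\geq 0$, we put
\[d(h)=\max\{2h-3,\, 0\}.\]

\begin{lem}\label{lem-birman}
Let $R=S_{h,b}$ with $\chi(R)<0$.
The homomorphism $\PMod(R)\to \Mod(\bar R)$ is surjective.
Its kernel has a series of normal subgroups of $\PMod(R)$ with $|\chi(R)|-1-d(h)$ successive quotients, each of which is a surface group.
\end{lem}

\begin{proof}
If $\chi(S_{h,j})<0$, then we have the Birman exact sequence
\[1\to \pi_1(S_{h,j})\to \PMod(S_{h,j+1})\to \PMod(S_{h,j})\to 1.\]
We also have $\PMod(S_{1,1})=\Mod(S_{1,0})$ and $\PMod(S_{0,3})=1$.
The number of quotients is thus $b$ if $h\geq 2$, $b-1$ if $h=1$, and $b-3$ if $h=0$.
\end{proof}

We denote by $\Br(S)$ the kernel of $\PMod(S)\to \Mod(\bar S)$.

Let $F$ be a closed connected surface of genus at least two, and let $F^{\circ}$ be the complement of an open disk in $F$.
We write $\Mod(F^{\circ},\partial)$ for the mapping class group in which homeomorphisms and isotopies fix the boundary pointwise.
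There is an exact sequence
\begin{equation}\label{eq-ut}
1\to \pi_1(UTF)\to \Mod(F^{\circ},\partial)\to \Mod(F)\to 1,
\end{equation}
where $UTF$ is the unit tangent bundle.
This is a closed aspherical $3$-manifold with $H_1(UTF;\Q)=H_1(F;\Q)$.
By Poincar\'e duality, the action of $\cali(F)$ on $H_*(\pi_1(UTF);\Q)$ is trivial.

A subsurface $Z$ of $F$ is called {\it admissible} if each of its components has non-empty boundary and negative Euler characteristic, and no component of $\partial Z$ bounds a disk in $F$.
We allow $Z$ to be empty.
Let $\Mod_Z(F)$ be the subgroup of $\Mod(F)$ consisting of classes of homeomorphisms supported in $Z$.
If $Z_1,\ldots,Z_r$ are the components of $Z$, then restriction defines an epimorphism
\begin{equation}\label{eq-cut}
\Mod_Z(F)\to \PMod(Z_1)\times \cdots \times \PMod(Z_r).
\end{equation}
Its kernel is the abelian group generated by the twists about the components of $\partial Z$.

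\subsection{Complexes associated to surfaces}\label{subsec-comp}

Let $F$ be a closed connected surface of genus $h\geq 2$.

\medskip

\noindent {\bf The complex of non-separating arcs.}
Fix two points $b_0$, $b_1$ of $\partial F^{\circ}$.
A simplex of $\cala(F^{\circ})$ is a finite set of isotopy classes of arcs from $b_0$ to $b_1$ that can be realized with disjoint interiors and connected complement.
The arcs of a simplex are linearly ordered at $b_0$.
An element of $\Mod(F^{\circ},\partial)$ preserving a simplex therefore fixes each of its vertices.

\begin{thm}[Harer \cite{harer}; see Theorem 4.8 in \cite{wahl}]\label{thm-harer}
The complex $\cala(F^{\circ})$ is $(2h-2)$-connected.
\end{thm}

\noindent {\bf The complex of cycles.}
An oriented multicurve in $F$ is {\it reduced} if no non-trivial linear combination of its curves with non-negative coefficients is null-homologous.
Equivalently, every edge of its oriented dual graph lies on an oriented cycle.
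Fix a non-zero class $x\in H_1(F;\Z)$.
The complex $\calb_x(F)$ has one cell for each reduced multicurve $M$ such that $x$ is a combination of the curves of $M$ with positive real coefficients.
The cell is the polytope of non-negative combinations of these curves that represent $x$.

\begin{thm}[Bestvina--Bux--Margalit \cite{bbm}; see Section 2 of \cite{hm}]\label{thm-bbm}
The complex $\calb_x(F)$ is contractible.
The cell of $M$ has dimension $r-1$, where $r$ is the number of components of $F\setminus M$.
\end{thm}

\subsection{The Torelli group}\label{subsec-tor}

Let $F$ be a closed connected surface of genus $h\geq 2$.
We use the following known facts.
\begin{enumerate}
\item[(T1)] The group $\cali(F)$ is residually torsion-free nilpotent \cite{bl}.
\item[(T2)] If $h\geq 3$, then $\cali(F)$ is finitely generated, and $H_1(\cali(F);\Q)$ is isomorphic to $\bigwedge^3H/H$ as a $\Mod(F)$-module, where $H=H_1(F;\Q)$ (see \cite{johnson1} and \cite{johnson3}).
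\item[(T3)] An element of $\cali(F)$ preserving a multicurve preserves each of its curves, together with an orientation of that curve \cite[Theorem 1.2]{iva}.
\item[(T4)] If a multicurve contains neither a separating curve nor a bounding pair, then no non-trivial multitwist about it lies in $\cali(F)$ \cite{vautaw}.
\end{enumerate}

A group is {\it locally indicable} if each of its non-trivial finitely generated subgroups surjects onto $\Z$.
This property holds for surface groups and for residually torsion-free nilpotent groups, and it passes to subgroups and extensions.
By (T1) and Lemma \ref{lem-birman}, the group $\cali(S_{g,p})$ is locally indicable for $g\geq 2$.

An action on an abelian group is called {\it unipotent} if it preserves a finite filtration and is trivial on the successive quotients.

\begin{lem}\label{lem-nil}
Let $S=S_{g,p}$ with $g\geq 3$, and let $E$ be a subgroup of $\PMod(S)$ acting unipotently on $H=H_1(\bar S;\Q)$.
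Then $E/(E\cap \gamma_c\cali(S))$ is virtually nilpotent for every $c$.
\end{lem}

\begin{proof}
Put $\cali=\cali(S)$.
By (T2) and the Birman exact sequences, $\cali$ is finitely generated.
Moreover, $H_1(\cali;\Q)$ has a $\PMod(S)$-invariant filtration whose successive quotients are $\bigwedge^3H/H$ and quotients of the modules $H_1(S_{g,j};\Q)$ with $j<p$.
Each of the latter modules is an extension of $H$ by a trivial module.
Hence $E$ acts unipotently on $H_1(\cali;\Q)$.

The abelian group $A_j=\gamma_j\cali/\gamma_{j+1}\cali$ is finitely generated, and $A_j\otimes \Q$ is a quotient of $H_1(\cali;\Q)^{\otimes j}$.
Let $E'$ be the finite index subgroup of $E$ that acts trivially on the torsion subgroups of $A_1,\ldots,A_{c-1}$.
The group $E'\cali$ acts unipotently on each of $A_1,\ldots,A_{c-1}$.
The quotient $E'\cali/\cali$ is a unipotent linear group, and so is nilpotent.
It follows that $E'\cali/\gamma_c\cali$ is nilpotent.
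\end{proof}

\subsection{$\ell^2$-Betti numbers}\label{subsec-l2}

Our general reference is \cite{luck}.
For a countable group $\Gamma$, we put
\[\nu(\Gamma)=\inf\{\, k\mid \bt_k(\Gamma)\neq 0\,\},\]
with $\nu(\Gamma)=\infty$ if all the numbers vanish.
Passing to a subgroup of finite index multiplies all $\ell^2$-Betti numbers by the index.
By Theorem 7.2 in \cite{luck}, we have
\begin{equation}\label{eq-normal}
\nu(\Gamma)\geq \nu(\Lambda)\quad \textrm{for every normal subgroup $\Lambda$ of $\Gamma$.}
\end{equation}

Let $\calu(\Gamma)$ be the algebra of operators affiliated with the von Neumann algebra of $\Gamma$, and let $\cald(\Gamma)$ be the division closure of $\Q\Gamma$ in $\calu(\Gamma)$.
If $\Gamma$ is locally indicable, then $\cald(\Gamma)$ is a division ring \cite{jl}, and
\[\bt_k(\Gamma)=\dim_{\cald(\Gamma)}H_k(\Gamma;\cald(\Gamma)).\]
If $\Lambda<\Gamma$, then $\cald(\Lambda)\subset \cald(\Gamma)$.
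If $\Lambda$ is normal in a group $G$, then $G$ normalizes $\cald(\Lambda)$ in $\calu(G)$, and representatives of the cosets in $G/\Lambda$ are linearly independent over $\cald(\Lambda)$ (see Section 10.2 of \cite{luck}).
The ring generated by $\cald(\Lambda)$ and $G$ is thus a crossed product $\cald(\Lambda)*(G/\Lambda)$.
As a right $\Q G$-module, it is $\cald(\Lambda)\otimes_{\Q\Lambda}\Q G$.

Let $D$ be a division ring of characteristic zero, $\Lambda\to D^{\times}$ a homomorphism and $V$ a left $\Q\Lambda$-module.
We write
\[H_k(\Lambda;D\otimes V)=\Tor_k^{\Q\Lambda}(D,V),\]
which is a left vector space over $D$, and we omit $V$ when $V=\Q$.
If $\Lambda<\Gamma$ and $\Gamma$ is locally indicable, then $H_k(\Lambda;\cald(\Gamma)\otimes V)$ is obtained from $H_k(\Lambda;\cald(\Lambda)\otimes V)$ by extension of scalars.
In particular, the two have the same dimension.
For a locally indicable group $\Gamma$, we put
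\[w(\Gamma)=\sup\{\, k\mid H_k(\Gamma;\cald(\Gamma)\otimes V)\neq 0 \textrm{ for some } V\,\}.\]
Then $\bt_k(\Gamma)=0$ for $k>w(\Gamma)$.

Suppose that $\Lambda$ acts on a complex $X$ so that the stabilizer $\Lambda_\sigma$ of each cell $\sigma$ fixes $\sigma$ pointwise.
There is a spectral sequence converging to equivariant homology,
\begin{equation}\label{eq-ss}
E^1_{j,q}=\bigoplus_{\sigma}H_q(\Lambda_\sigma;D\otimes V)\ \Longrightarrow\ H^{\Lambda}_{j+q}(X;D\otimes V),
\end{equation}
where $\sigma$ runs through representatives of the orbits of $j$-cells (see Chapter VII of \cite{brown}).
If $X$ is contractible, then the limit is $H_{j+q}(\Lambda;D\otimes V)$.
For locally indicable $\Lambda$ and contractible $X$, we thus have
\begin{equation}\label{eq-w}
w(\Lambda)\leq \sup_{\sigma}\,(\dim \sigma+w(\Lambda_\sigma)).
\end{equation}


\section{Strategy}\label{sec-str}

Fix $S=S_{g,p}$ with $g\geq 3$, and put $N=\gamma_c\cali(S)$.
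We consider subgroups $G$ of $\PMod(S)$, called towers, that map onto the mapping class group of a closed surface with a kernel built from surface groups and abelian groups.
Each tower has a height.
It is obtained by counting $1$ for each surface group and $d(h)$ for each component of genus $h$ of the closed surface.
The group $\PMod(S)$ is a tower of height $2g+p-3$.
We show by induction on genus that the $\ell^2$-homology of $G\cap N$ is concentrated in the degree equal to the height.

\medskip

\noindent {\bf Step 1.}
If no component has genus at least two, then $G\cap N$ lies in the kernel.
By Lemma \ref{lem-nil}, this kernel is virtually nilpotent modulo $N$.
Theorem \ref{thm-growth} gives one degree of vanishing for each surface group, even though $N$ may meet each of them in a free group of infinite rank.

\medskip

\noindent {\bf Step 2.}
If a component $F$ has genus $h\geq 2$, we pull $G\cap N$ back along the extension (\ref{eq-ut}), keeping the original coefficients.
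This does not change the first non-zero homology group.
The new group acts on Harer's complex.
Cutting $F^{\circ}$ along the arcs of a $j$-simplex lowers the genus and lowers the height by exactly $j$.
This gives vanishing below the height.

\medskip

\noindent {\bf Step 3.}
Cutting $F$ along the multicurve of a $j$-cell of the complex of cycles also lowers the height by exactly $j$.
This gives vanishing above the height.
The inductive use of this complex follows the computation of cohomological dimension in \cite{bbm}.

\medskip

\noindent {\bf Step 4.}
By Steps 2 and 3, the spectral sequence for the complex of cycles is concentrated in a single total degree, and so it degenerates.
Infinitely many orbits of cells contribute to it.


\section{Extensions of groups}\label{sec-ext}

\subsection{Comparison of growth}

The count below is a variant of the classical proof that a domain of subexponential growth satisfies the Ore condition.

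\begin{proof}[Proof of Theorem \ref{thm-growth}]
Put $\Lambda=E\cap N$ and $D=\cald(\Lambda)$.
By (\ref{eq-normal}), we have $\bt_j(N)=0$ for $j<k$.
It remains to show that $H_k(N;\cald(N))=0$.

For a subgroup $L$ with $\Lambda<L<G$, put $R_L=D*(L/\Lambda)$.
Choose a free resolution $P_*$ of $\Q$ over $\Q G$.
For every such $L$, we have
\[D\otimes_{\Q\Lambda}P_*=R_L\otimes_{\Q L}P_*.\]
Taking $L=G$, we see that $M=H_k(\Lambda;D)$ is a left $R_G$-module.
Taking $L=E$, we see that $M=H_k(E;R_E)$ as an $R_E$-module.
The ring $R_E$ is Noetherian because $E/\Lambda$ is finitely generated and virtually nilpotent.
Since $E$ is of type $FP_\infty$, the module $M$ is finitely generated over $R_E$.
Taking $L=N$, we see that the inclusion $R_N\subset \cald(N)$ induces an $R_N$-linear map
\[\theta\colon M\to H_k(N;\cald(N)).\]
We have $H_j(\Lambda;\cald(N))=0$ for $j<k$.
By the Hochschild--Serre spectral sequence, the map $H_k(\Lambda;\cald(N))\to H_k(N;\cald(N))$ is surjective.
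The image of $\theta$ therefore spans $H_k(N;\cald(N))$ over $\cald(N)$, and it suffices to prove $\theta=0$.

Pick $z\in M$.
Choose a finite dimensional $D$-subspace $W$ of $M$ that contains $z$ and generates $M$ over $R_E$.
For $t\in G$, the set $tW$ is a $D$-subspace of the same dimension, and it depends only on the coset $t\Lambda$.
For a subset $A$ of $G/\Lambda$, we write $AW$ for the sum of the subspaces $tW$ with $t\Lambda\in A$.

Choose $s_1,s_2\in N$ whose images in $N/\Lambda$ freely generate a free group.
There is a finite subset $A$ of $E/\Lambda$ with $s_1W+s_2W\subset AW$.
Since $[N,E]<\Lambda$, the images of $s_1$ and $s_2$ in $G/\Lambda$ commute with all elements of $E/\Lambda$.
Hence, for every $r\geq 0$,
\[s_iA^rW=A^rs_iW\subset A^{r+1}W.\]
It follows that $uz\in A^rW$ for each of the $2^r$ positive words $u$ of length $r$ in $s_1$ and $s_2$.

The dimension of $A^rW$ is at most $|A^r|\dim W$.
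This is bounded by a polynomial in $r$ because $E/\Lambda$ is virtually nilpotent.
For large $r$, there are thus elements $a_u\in D$, not all zero, with
\[\Bigl(\sum_u a_uu\Bigr)z=0.\]
The words $u$ lie in distinct cosets of $\Lambda$, so $\sum_ua_uu$ is a non-zero element of $R_N$.
It is invertible in the division ring $\cald(N)$.
We conclude that $\theta(z)=0$.
\end{proof}

\begin{defn}
A {\it layering} of a group $E$ is a series
\[1=E_0\lhd E_1\lhd \cdots \lhd E_l=E\]
in which each $E_i/E_{i-1}$ is a finitely generated abelian group or a surface group.
Its {\it length} is the number of quotients that are surface groups.
\end{defn}

\begin{cor}\label{cor-layer-low}
Let $E$ be a group with a layering of length $m$.
If $N$ is a locally indicable normal subgroup of $E$ with $E/N$ virtually nilpotent, then $\nu(N)\geq m$.
\end{cor}

\begin{proof}
Put $N_i=N\cap E_i$.
Each $E_i$ is of type $FP_\infty$, and each $E_i/N_i$ is virtually nilpotent.
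We have $\nu(N_i)\geq \nu(N_{i-1})$ by (\ref{eq-normal}).
Suppose that $E_i/E_{i-1}$ is a surface group.
Its normal subgroup $N_i/N_{i-1}$ has virtually nilpotent quotient, so it is non-trivial and contains a non-abelian free group.
Theorem \ref{thm-growth}, applied to the normal subgroups $E_{i-1}$ and $N_i$ of $E_i$, gives $\nu(N_i)\geq \nu(N_{i-1})+1$.
\end{proof}

\subsection{Vanishing in high degrees}

\begin{lem}\label{lem-w}
Let $\Lambda$ be a normal subgroup of a locally indicable group $\Gamma$.
\begin{enumerate}
\item[(i)] If $\Gamma/\Lambda$ is finitely generated and abelian, then $w(\Gamma)\leq w(\Lambda)$.
\item[(ii)] If $\Gamma/\Lambda$ embeds in a surface group, then $w(\Gamma)\leq w(\Lambda)+1$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (i), the subring $R=\cald(\Lambda)*(\Gamma/\Lambda)$ of $\cald(\Gamma)$ is a Noetherian domain, and hence an Ore domain.
The division ring $\cald(\Gamma)$ contains its ring of fractions and is therefore flat over $R$.
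For every $\Q\Gamma$-module $V$, we obtain
\[\Tor_k^{\Q\Gamma}(\cald(\Gamma),V)=\cald(\Gamma)\otimes_R\Tor_k^{\Q\Gamma}(R,V)=\cald(\Gamma)\otimes_R\Tor_k^{\Q\Lambda}(\cald(\Lambda),V).\]
This proves assertion (i).

If $\Gamma/\Lambda$ is free, then $\Gamma$ acts on a tree with all stabilizers equal to $\Lambda$, and (\ref{eq-w}) gives assertion (ii).
Otherwise $\Gamma/\Lambda$ is the fundamental group of a closed surface.
Splitting it along a simple closed curve, we obtain an action of $\Gamma$ on a tree.
Modulo $\Lambda$, the vertex stabilizers are free and the edge stabilizers are cyclic.
By the cases already treated, the former satisfy $w\leq w(\Lambda)+1$ and the latter satisfy $w\leq w(\Lambda)$.
We apply (\ref{eq-w}) once more.
\end{proof}

Intersecting a subgroup with the terms of a layering, we obtain the following:

\begin{cor}\label{cor-layer-high}
If $E$ has a layering of length $m$, then $w(\Gamma)\leq m$ for every locally indicable subgroup $\Gamma$ of $E$.
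\end{cor}

\subsection{Pulling back coefficients}

\begin{lem}\label{lem-pull}
Let $1\to P\to \tilde\Gamma\to \Gamma\to 1$ be an exact sequence such that $\Gamma$ acts trivially on $H_*(P;\Q)$.
Suppose that $\Gamma$ is a subgroup of a locally indicable group $\Delta$, and put $D=\cald(\Delta)$.
Then the natural map $H_k(\tilde\Gamma;D)\to H_k(\Gamma;D)$ is an isomorphism for all $k\leq \nu(\Gamma)$.
\end{lem}

\begin{proof}
The Hochschild--Serre spectral sequence has $E^2_{a,b}=H_a(\Gamma;D)\otimes_{\Q}H_b(P;\Q)$, and this vanishes for $a<\nu(\Gamma)$.
\end{proof}


\section{Towers}\label{sec-tower}

From now on, we fix $S=S_{g,p}$ with $g\geq 3$ and an integer $c\geq 1$.
We put
\[\cali=\cali(S),\quad N=\gamma_c\cali,\quad D=\cald(\cali).\]

\begin{defn}\label{defn-tower}
A {\it tower} consists of a subgroup $G$ of $\PMod(S)$, closed connected surfaces $F_1,\ldots,F_s$ with $s\geq 0$, an epimorphism
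\[\rho\colon G\to \Mod(F_1)\times \cdots \times \Mod(F_s)\]
and a layering of $\ker \rho$.
We require that $H_1(\bar S;\Q)$ have a $G$-invariant filtration whose successive quotients are the modules $H_1(F_i;\Q)$, $i=1,\ldots,s$, and some trivial modules.

Let $m$ be the length of the layering and $h_i$ the genus of $F_i$.
The {\it genus} of the tower is $h_1+\cdots+h_s$, and its {\it height} is
\[\delta(G)=m+d(h_1)+\cdots+d(h_s).\]
\end{defn}

By Lemma \ref{lem-birman}, the map $\PMod(S)\to \Mod(\bar S)$ makes $\PMod(S)$ into a tower of height $2g+p-3$.
The condition on homology has two consequences:
\begin{enumerate}
\item[(a)] The group $\ker \rho$ acts unipotently on $H_1(\bar S;\Q)$.
\item[(b)] The image of $G\cap \cali$ in $\Mod(F_i)$ acts trivially on $H_1(F_i;\Q)$.
In particular, if all $h_i\leq 1$, then $G\cap \cali<\ker \rho$.
\end{enumerate}

Suppose that $F=F_1$ has genus $h\geq 2$, and let $\rho_1\colon G\to \Mod(F)$ be the first coordinate of $\rho$.
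For an admissible subsurface $Z$ of $F$, we put
\[G_Z=\rho_1^{-1}(\Mod_Z(F)).\]
In particular, $G_{\emptyset}=\ker \rho_1$.

\begin{lem}\label{lem-cut}
Let $Z_1,\ldots,Z_r$ be the components of $Z$, where $r\geq 0$.
The group $G_Z$ is a tower with surfaces $\bar Z_1,\ldots,\bar Z_r,F_2,\ldots,F_s$, and
\[\delta(G_Z)=\delta(G)-(2h-3)+|\chi(Z)|-r.\]
\end{lem}

\begin{proof}
Composing (\ref{eq-cut}) with the maps $\PMod(Z_j)\to \Mod(\bar Z_j)$, we obtain an epimorphism from $\Mod_Z(F)$ onto $\prod_j\Mod(\bar Z_j)$.
Let $h_j'$ be the genus of $Z_j$.
By Lemma \ref{lem-birman}, the kernel has a layering of length $\sum_j(|\chi(Z_j)|-1-d(h_j'))$.
This gives the required epimorphism from $G_Z$.
Its kernel is an extension of the group just described by $\ker\rho$, and we concatenate the two layerings.
The formula for the height follows.

Let $B\subset A$ be the images of $H_1(\partial Z;\Q)$ and $H_1(Z;\Q)$ in $H_1(F;\Q)$.
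The group $\Mod_Z(F)$ acts trivially on $B$ and on $H_1(F;\Q)/A$.
The subspace $B$ is the radical of the intersection form on $A$, and $A/B=\bigoplus_jH_1(\bar Z_j;\Q)$.
Using these subspaces, we refine the filtration of $H_1(\bar S;\Q)$ for $G$ to one for $G_Z$.
\end{proof}


\section{Vanishing below the height}\label{sec-low}

\begin{prop}\label{prop-low}
For every tower $G$, we have $\nu(G\cap N)\geq \delta(G)$.
\end{prop}

\begin{proof}
We argue by induction on the genus of the tower.
Put $\Gamma=G\cap N$ and $\delta=\delta(G)$.

Suppose first that all $h_i\leq 1$, and put $E=\ker\rho$.
By (b), we have $\Gamma=E\cap N$.
By (a) and Lemma \ref{lem-nil}, the quotient $E/\Gamma$ is virtually nilpotent.
The layering of $E$ has length $\delta$, so Corollary \ref{cor-layer-low} applies.

We may now assume that $F=F_1$ has genus $h\geq 2$.
Let $\tilde\Gamma$ be the fiber product of $\Gamma$ and $\Mod(F^{\circ},\partial)$ over $\Mod(F)$.
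It acts on $D$ through $\Gamma$, and on $X=\cala(F^{\circ})$ through $\Mod(F^{\circ},\partial)$.
By (\ref{eq-ut}), it is an extension of $\Gamma$ by $\pi_1(UTF)$.
By (b), this extension satisfies the hypothesis of Lemma \ref{lem-pull}.
If we had $k=\nu(\Gamma)<\delta$, then that lemma would give $H_k(\tilde\Gamma;D)\neq 0$.
It therefore suffices to prove
\begin{equation}\label{eq-goal}
H_k(\tilde\Gamma;D)=0\quad \textrm{for all } k<\delta.
\end{equation}

Let $\Gamma_0$ be the kernel of $\tilde\Gamma\to \Mod(F^{\circ},\partial)$.
It acts trivially on $X$, and it projects isomorphically onto $G_{\emptyset}\cap N$.
By Lemma \ref{lem-cut}, the tower $G_{\emptyset}$ has smaller genus than $G$ and has height $\delta-(2h-3)$.
The induction hypothesis and the Hochschild--Serre spectral sequence give
\begin{equation}\label{eq-kernel}
H_a(L;D\otimes V)=0\quad \textrm{for all } a<\delta-(2h-3),
\end{equation}
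whenever $\Gamma_0<L<\tilde\Gamma$ and $V$ is a $\Q L$-module on which $\Gamma_0$ acts trivially.

We first compare $H_*(\tilde\Gamma;D)$ with the equivariant homology of $X$.
Let $\tilde C$ be the augmented rational chain complex of $X$, and let $\mathbb{H}_*$ be the homology of $\tilde\Gamma$ with coefficients in $D\otimes \tilde C$.
There is an exact sequence
\[H_k^{\tilde\Gamma}(X;D)\to H_k(\tilde\Gamma;D)\to \mathbb{H}_{k-1},\]
and there is a spectral sequence
\[E^2_{a,b}=H_a(\tilde\Gamma;D\otimes \tilde H_b(X;\Q))\ \Longrightarrow\ \mathbb{H}_{a+b}.\]
The term $E^2_{a,b}$ vanishes for $b\leq 2h-2$ by Theorem \ref{thm-harer}, and for $a<\delta-(2h-3)$ by (\ref{eq-kernel}).
Hence $\mathbb{H}_i=0$ for $i\leq \delta+1$.
In view of (\ref{eq-ss}), equality (\ref{eq-goal}) is reduced to the following assertion:
for every $j$-simplex $\sigma$ of $X$,
\begin{equation}\label{eq-stab}
H_q(\tilde\Gamma_\sigma;D)=0\quad \textrm{for all } q<\delta-j.
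\end{equation}

If $j\geq 2h-3$, then (\ref{eq-stab}) follows from (\ref{eq-kernel}).
Assume $j\leq 2h-4$.
Let $Z$ be the complement in $F^{\circ}$ of an open regular neighborhood of the union of $\partial F^{\circ}$ and the $j+1$ arcs of $\sigma$.
It is connected, and
\[\chi(Z)=(1-2h)+(j+1)=2-2h+j\leq -2.\]
Its complement in $F$ is a disk with $j+1$ bands attached, which is connected and is not a disk.
Thus $Z$ is admissible.
Since $Z$ has non-empty boundary and $\chi(Z)\geq \chi(F)$, its genus is less than $h$.
By Lemma \ref{lem-cut}, the tower $G_Z$ has smaller genus than $G$, and
\[\delta(G_Z)=\delta-(2h-3)+(2h-2-j)-1=\delta-j.\]

The stabilizer of $\sigma$ in $\Mod(F^{\circ},\partial)$ consists of the classes of homeomorphisms supported in $Z$.
It maps onto $\Mod_Z(F)$.
The kernel of this map consists of multitwists about $\partial Z$, and so it is central.
Hence $\tilde\Gamma_\sigma$ is a central extension of $G_Z\cap N$.
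The induction hypothesis gives $\nu(G_Z\cap N)\geq \delta-j$, and Lemma \ref{lem-pull} then gives (\ref{eq-stab}).
\end{proof}


\section{Vanishing above the height}\label{sec-high}

\begin{lem}\label{lem-cell}
Let $G$ be a tower in which $F=F_1$ has genus $h\geq 2$, and let $\Gamma$ be a subgroup of $G\cap \cali$.
For any non-zero $x\in H_1(F;\Z)$, the group $\Gamma$ acts on $\calb_x(F)$ through $\rho_1$.
Let $\sigma$ be the cell of a multicurve $M$, and let $Z$ be the complement of an open regular neighborhood of $M$ in $F$.
Then the following assertions hold:
\begin{enumerate}
\item[(i)] We have $\Gamma_\sigma=\Gamma\cap G_Z$, and this group fixes $\sigma$ pointwise.
\item[(ii)] The tower $G_Z$ has smaller genus than $G$, and $\delta(G_Z)=\delta(G)-\dim\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
By (b), we have $\rho_1(\Gamma)<\cali(F)$, so $\Gamma$ fixes $x$.
By (T3), an element of $\cali(F)$ preserving $M$ is represented by a homeomorphism that is the identity near $M$.
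Assertion (i) follows.

Since $x\neq 0$, the multicurve $M$ contains a non-separating curve.
The genera of the components of $Z$ thus add up to less than $h$.
Let $r$ be the number of these components.
We have $|\chi(Z)|=2h-2$, and Lemma \ref{lem-cut} gives $\delta(G_Z)=\delta(G)-(r-1)$.
By Theorem \ref{thm-bbm}, we have $r-1=\dim\sigma$.
\end{proof}

\begin{prop}\label{prop-high}
For every tower $G$ and every subgroup $\Gamma$ of $G\cap \cali$, we have $w(\Gamma)\leq \delta(G)$.
\end{prop}

\begin{proof}
We again use induction on the genus.
If all $h_i\leq 1$, then $\Gamma<\ker\rho$ by (b), and Corollary \ref{cor-layer-high} applies.
Otherwise we may assume $h_1\geq 2$, and we let $\Gamma$ act on the contractible complex $\calb_x(F_1)$ for some $x\neq 0$.
By Lemma \ref{lem-cell} and the induction hypothesis, we have $w(\Gamma_\sigma)\leq \delta(G)-\dim\sigma$ for every cell $\sigma$.
The proposition follows from (\ref{eq-w}).
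\end{proof}


\section{Proof of Theorem \ref{thm-main} and its corollaries}\label{sec-proof}

Put $n=2g+p-3$, and regard $G=\PMod(S)$ as a tower of height $n$ with the single surface $\bar S$.

\begin{prop}\label{prop-inf}
If $N<\Gamma<\cali$, then $\bt_n(\Gamma)=\infty$.
\end{prop}

\begin{proof}
Take a cycle with $2g-2$ vertices, and join each pair of opposite vertices by an edge.
The result is a trivalent graph that cannot be disconnected by removing at most two edges.
Orient the cycle coherently and the other edges arbitrarily.
Every edge then lies on an oriented cycle.
Let $M$ be an oriented pants decomposition of $\bar S$ with this dual graph.
It is reduced, and it contains neither a separating curve nor a bounding pair.
Let $x\in H_1(\bar S;\Z)$ be the sum of the classes of its curves.
Then $x\neq 0$, and $M$ defines a cell $\tau$ of $\calb_x(\bar S)$.

Let $\sigma$ be any cell of $\calb_x(\bar S)$, and let $Z$ be the associated subsurface.
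By Lemma \ref{lem-cell}, the stabilizer $\Gamma_\sigma$ lies in $G_Z\cap \cali$, it contains $G_Z\cap N$ as a normal subgroup, and $\delta(G_Z)=n-\dim\sigma$.
Propositions \ref{prop-low} and \ref{prop-high} and inequality (\ref{eq-normal}) show that
\[\bt_q(\Gamma_\sigma)=0\quad \textrm{for all } q\neq n-\dim\sigma.\]
The spectral sequence (\ref{eq-ss}) with coefficients in $D$ is thus concentrated in total degree $n$, and all its differentials vanish.
We obtain
\begin{equation}\label{eq-sum}
\bt_n(\Gamma)=\sum_{\sigma}\bt_{n-\dim\sigma}(\Gamma_\sigma),
\end{equation}
where $\sigma$ runs through representatives of all $\Gamma$-orbits of cells.
Each term is a non-negative integer or $\infty$, and it is zero only if $\nu(\Gamma_\sigma)=\infty$.

Let $L$ be the Lagrangian subspace of $H_1(\bar S;\Q)$ spanned by the curves of $M$.
Choose a simple closed curve whose class is orthogonal to $x$ and does not lie in $L$, and let $t$ be the twist about it.
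Then $t$ fixes $x$, and the subspaces $t^iL$ with $i\in \Z$ are pairwise distinct.
The cells $\tau_i=t^i\tau$ therefore lie in pairwise distinct $\Gamma$-orbits.

By (T3), an element of $\cali(\bar S)$ preserving the pants decomposition $t^iM$ is a multitwist about it.
By (T4), it is trivial.
Hence $\Gamma_{\tau_i}=\Gamma\cap \Br(S)$.
This group contains $\gamma_c\Br(S)$, and so it is subnormal in $\Br(S)$.
The group $\Br(S)$ is an iterated extension of $p$ surface groups, and is trivial if $p=0$.
It thus has a finite classifying space with non-zero Euler characteristic, which implies $\nu(\Br(S))<\infty$.
Repeated use of (\ref{eq-normal}) gives $\nu(\Gamma_{\tau_i})<\infty$.
Infinitely many terms in (\ref{eq-sum}) are therefore at least $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The subgroup $N$ is normal in $\Mod^*(S)$.
Under the hypothesis of (i), the group $\Gamma$ has finite index in $\Gamma N$.
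Proposition \ref{prop-low} and inequality (\ref{eq-normal}) give
\[\nu(\Gamma)=\nu(\Gamma N)\geq \nu(N)\geq n.\]
Assertion (ii) follows from Proposition \ref{prop-high} applied to $\Gamma\cap \cali$.
Under both hypotheses, $\Gamma\cap \cali$ has finite index in $\Gamma$ and in $(\Gamma\cap \cali)N$.
Proposition \ref{prop-inf} applies to the last group and proves assertion (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-me}]
By Gaboriau's theorem \cite{gab}, the sequences of $\ell^2$-Betti numbers of two measure equivalent countable groups differ by a positive finite factor.
Any group measure equivalent to $\Gamma$ thus has $\bt_n=\infty$ and $\bt_k=0$ for $k\neq n$.
A group of type $FP_n$ over $\Q$ has $\bt_n<\infty$.
The last assertion follows from $n=|\chi(S)|-1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-top}]
Here $n=2g-3$.
By \cite{bbm}, the cohomological dimension of $\Gamma$ is at most $n$.
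Hence $\Q$ has a free resolution $P_*$ of length $n$ over $\Q\Gamma$.
The spaces $H_n(\Gamma;\cald(\Gamma))$ and $H_n(\Gamma;\Q)$ are the kernels of the maps induced by $\partial\colon P_n\to P_{n-1}$.
The first is infinite dimensional by Theorem \ref{thm-main}.
Given $r$, we can thus find finitely many basis elements of $P_n$ on whose span the map induced by $\partial$ over $\cald(\Gamma)$ has a kernel of dimension at least $r$.

By (T1), the group $\Gamma$ is residually torsion-free nilpotent.
By a theorem of Jaikin-Zapirain \cite{jaikin}, the ring $\cald(\Gamma)$ is then the universal division ring of fractions of $\Q\Gamma$.
This means that the rank over $\cald(\Gamma)$ of a finite matrix with entries in $\Q\Gamma$ is at least the rank of its image under any homomorphism from $\Q\Gamma$ to a division ring.
Applying this to the augmentation $\Q\Gamma\to \Q$, we obtain $\dim H_n(\Gamma;\Q)\geq r$.
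\end{proof}


\begin{thebibliography}{99}

\bibitem{bl} H. Bass and A. Lubotzky, Linear-central filtrations on groups, Contemp. Math. {\bf 169} (1994), 45--98.

\bibitem{bbm} M. Bestvina, K.-U. Bux and D. Margalit, The dimension of the Torelli group, J. Amer. Math. Soc. {\bf 23} (2010), 61--105.

\bibitem{bm} T. E. Brendle and D. Margalit, Commensurations of the Johnson kernel, Geom. Topol. {\bf 8} (2004), 1361--1384.

\bibitem{bm-normal} T. E. Brendle and D. Margalit, Normal subgroups of mapping class groups and the metaconjecture of Ivanov, J. Amer. Math. Soc. {\bf 32} (2019), 1009--1070.

\bibitem{brown} K. S. Brown, {\it Cohomology of groups}, Grad. Texts in Math. 87, Springer, 1982.

\bibitem{cg} J. Cheeger and M. Gromov, $L_2$-cohomology and group cohomology, Topology {\bf 25} (1986), 189--215.

\bibitem{ck} I. Chifan and Y. Kida, OE and $W^*$ superrigidity results for actions by surface braid groups, Proc. Lond. Math. Soc. {\bf 111} (2015), 1431--1470.

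\bibitem{farb-ivanov} B. Farb and N. V. Ivanov, Torelli buildings and their automorphisms, arXiv:1410.6223.

\bibitem{fm} B. Farb and D. Margalit, {\it A primer on mapping class groups}, Princeton Univ. Press, 2012.

\bibitem{gab} D. Gaboriau, Invariants $\ell^2$ de relations d'\'equivalence et de groupes, Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 95} (2002), 93--150.

\bibitem{gn} D. Gaboriau and C. No\^us, On the top-dimensional $\ell^2$-Betti numbers, Ann. Fac. Sci. Toulouse Math. {\bf 30} (2021).

\bibitem{gai-top} A. A. Gaifullin, On the top homology group of the Johnson kernel, Mosc. Math. J. {\bf 22} (2022).

\bibitem{gai-inf} A. A. Gaifullin, On infinitely generated homology of Torelli groups, St. Petersburg Math. J. {\bf 35} (2024).

\bibitem{gai-fg} A. A. Gaifullin, Finite generation, algebraicity, and representation stability for homology of Torelli groups, arXiv:2606.13517.

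\bibitem{gai-3} A. A. Gaifullin, Finite generation of the second homology group of the genus three Torelli group, arXiv:2611.20353.

\bibitem{gromov} M. Gromov, K\"ahler hyperbolicity and $L_2$-Hodge theory, J. Differential Geom. {\bf 33} (1991), 263--292.

\bibitem{harer} J. L. Harer, Stability of the homology of the mapping class groups of orientable surfaces, Ann. of Math. {\bf 121} (1985), 215--249.

\bibitem{hm} A. Hatcher and D. Margalit, Generating the Torelli group, Enseign. Math. {\bf 58} (2012), 165--188.

\bibitem{iva} N. V. Ivanov, {\it Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr. 115, Amer. Math. Soc., 1992.

\bibitem{jaikin} A. Jaikin-Zapirain, The universality of Hughes-free division rings, Selecta Math. {\bf 27} (2021), Paper No. 74.

\bibitem{jl} A. Jaikin-Zapirain and D. L\'opez-\'Alvarez, The strong Atiyah and L\"uck approximation conjectures for one-relator groups, Math. Ann. {\bf 376} (2020), 1741--1793.

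\bibitem{johnson1} D. Johnson, The structure of the Torelli group I, Ann. of Math. {\bf 118} (1983), 423--442.

\bibitem{johnson2} D. Johnson, The structure of the Torelli group II, Topology {\bf 24} (1985), 113--126.

\bibitem{johnson3} D. Johnson, The structure of the Torelli group III, Topology {\bf 24} (1985), 127--144.

\bibitem{kida-mem} Y. Kida, The mapping class group from the viewpoint of measure equivalence theory, Mem. Amer. Math. Soc. {\bf 196} (2008), no. 916.

\bibitem{kida-inj} Y. Kida, Injections of the complex of separating curves into the Torelli complex, arXiv:0911.3926.

\bibitem{luck} W. L\"uck, {\it $L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem{mcmullen} C. T. McMullen, The moduli space of Riemann surfaces is K\"ahler hyperbolic, Ann. of Math. {\bf 151} (2000), 327--357.

\bibitem{mess} G. Mess, The Torelli groups for genus 2 and 3 surfaces, Topology {\bf 31} (1992), 775--790.

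\bibitem{st} R. Sauer and A. Thom, A spectral sequence to compute $L^2$-Betti numbers of groups and groupoids, J. Lond. Math. Soc. {\bf 81} (2010), 747--773.

\bibitem{vautaw} W. R. Vautaw, Abelian subgroups of the Torelli group, Algebr. Geom. Topol. {\bf 2} (2002), 157--170.

\bibitem{wahl} N. Wahl, Homological stability for mapping class groups of surfaces, in {\it Handbook of moduli}, Vol. III, Int. Press, 2013; arXiv:1006.4476.

\end{thebibliography}

\end{document}
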